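\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\V}{\mathbb V}
\newcommand{\calF}{\mathcal F}
\newcommand{\calM}{\mathcal M}
\newcommand{\calO}{\mathcal O}
\newcommand{\calS}{\mathcal S}
\newcommand{\eps}{\varepsilon}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\pt}{\mathrm{pt}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\rf}{rf}

\begin{document}

\title{Irreducibility and ramification of the quantum differential equation of a Fano manifold}
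\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the minimal differential operator annihilating the quantum period of any Fano manifold is irreducible, and that the same holds for the regularized quantum period. The operator determines a graded subquotient of cohomology, together with quantum multiplication by the first Chern class. This subquotient satisfies the hard Lefschetz theorem, and the ramification defect of the regularized equation is the dimension of its middle primitive part. In particular, the regularized equation of an odd-dimensional Fano manifold is extremal as soon as a descendant invariant with two point insertions is nonzero. The proofs use a $p$-adic Frobenius structure, which we construct from quantum K-theory.
\end{abstract}

\section{Introduction}\label{intro}

The quantum period of a Fano manifold $X$, and its regularization, are the series
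\[
G_X(t)=\sum_{D\ge0}g_Dt^D,\qquad \hat G_X(t)=\sum_{D\ge0}D!\,g_Dt^D .
\]
Here $g_0=1$, $g_1=0$, and for $D\ge2$ the number $g_D$ is the genus zero invariant $\lan\psi^{D-2}\pt\ran$, summed over curve classes of anticanonical degree $D$. Let $Q_X$ and $\hat Q_X$ be the differential operators of least order over $\C(t)$ which annihilate these series. For $\C P^n$ we have
\[
Q_X=\partial^{n+1}-(n+1)^{n+1}t^{n+1},\qquad \partial=t\tfrac d{dt}.
\]
This operator is irreducible, and the grading and quantum product of $\C P^n$ can be read off from it.

Guest and Sakai \cite{GS} showed how to recover the product, grading and pairing of a weighted projective space from its hypergeometric operator. They proposed a similar method for Fano hypersurfaces, starting from the irreducible operator which remains after common factors are cancelled. On a larger scale, the programme of Golyshev \cite{Go07}, \cite{Go08} and of Coates, Corti, Galkin, Golyshev and Kasprzyk \cite{CCGGK} aims to classify Fano manifolds by means of $\hat Q_X$. It rests on the expectation that the solutions of $\hat Q_X$ form an irreducible local system of very low ramification.

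The evidence comes from cases where the operator or a mirror is known explicitly. These include hypergeometric operators \cite{Ka}, minuscule flag manifolds \cite{LT}, Fano threefolds \cite{CCGGK}, and certain fourfolds \cite{CGKS}. For arbitrary $X$ the local structure at the irregular singular point is known, by a theorem of Chen \cite{Ch}. We know of no general result on irreducibility, or on how much of quantum cohomology the operator remembers.

Our first result is that $Q_X$ and $\hat Q_X$ are irreducible for every Fano manifold. The D-module of $Q_X$ is the quantum connection on an explicit graded subquotient $M$ of the cohomology of $X$.

Our second result is that $Q_X$ determines $M$, with its grading and with the operator of quantum multiplication by $c_1(X)$. Thus the principle behind \cite{GS}, that the scalar operator carries this geometric information, is valid for all Fano manifolds.

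Our third result is the hard Lefschetz theorem for $M$, and an exact formula for the ramification of $\hat Q_X$. The formula shows that $\hat Q_X$ is extremal whenever the top degree $k$ of $M$ is odd. We prove that $k=\dim X$ if and only if a descendant invariant with two point insertions is nonzero. This is a form of symplectic rational connectedness. It is expected for all Fano manifolds, and Wu \cite{Wu} has proved it when the pseudoindex is at least half the dimension. We do not prove it in general, and it is a hypothesis in Theorem \ref{mainB}. Theorem \ref{mainA} needs no such hypothesis.

The method is arithmetic. In section \ref{frob} we construct a Frobenius structure on the quantum connection for all large primes, with bounds on a disc much larger than overconvergence requires. An overconvergent Frobenius structure was conjectured by Bai, Pomerleano and Seidel \cite{BPS}, who proved their conjecture for toric Fano manifolds and Grassmannians. The idea that such structures come from quantum K-theory near roots of unity appears, for quiver varieties and quasimaps, in \cite{Sm}, \cite{KS}, \cite{BL}. Our geometric input is the theorem of Givental and Tonita \cite{GT}. In section \ref{direct} we show that the bounds force any Frobenius-stable submodule to be constant and graded modulo $p$. This gives irreducibility, after which the purity theorem of Abe and Lafforgue gives hard Lefschetz. Section \ref{reg} treats $\hat Q_X$.

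\section{Notation for quantum cohomology}\label{notation}

Let $X$ be a Fano manifold of dimension $n\ge1$. We write $H^j=H^{2j}(X;\Q)$ and $H=\bigoplus H^j$, with Poincar\'e pairing $(\ ,\ )$. Quantum multiplication by $c_1=c_1(X)$, where a curve of class $d$ is weighted by $t^{c_1\cdot d}$, has the form
\[
K(t)=K_0+K_1t+\dots+K_{n+1}t^{n+1}.
\]
The operator $K_m$ is self-adjoint and has degree $1-m$. The operator $N=K_0$ is the cup product with $c_1$.

More generally, a {\em graded system} will mean a finite-dimensional graded $\Q$-vector space $V=\bigoplus_{j\ge0}V^j$ with operators $K_m$ of degree $1-m$ for $m\ge0$. We put $N=K_0$ and $K(t)=\sum K_mt^m$, and we write $\mu$ for the operator which acts by $j$ on $V^j$. The connection of $V$ is
\[
\nabla=\partial+K(t).
\]
(We have set $\hbar=1$; it can be restored by using the grading.) As $N$ is nilpotent, there is a unique $L\in1+t\End(V)[[t]]$ such that
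\[
L\circ\nabla=(\partial+N)\circ L .
\]
It preserves every subspace which is stable under all $K_m$. For $V=H$ it is the usual fundamental solution,
\[
(L\alpha,\beta)=(\alpha,\beta)+\sum_{d\ne0}t^{c_1\cdot d}\Big\lan\alpha,\frac\beta{1-\psi}\Big\ran_{0,2,d}.
\]
Let $\ell=(\ \cdot\ ,\pt)$ be the projection of $H$ to $H^0=\Q$. Then $\ell N=0$, so $\ell L$ intertwines $\nabla$ with $\partial$. The string equation gives $G_X=\ell(L1)$.

\begin{definition}
Let $I\subseteq H$ be the span of the vectors $K_{m_1}\cdots K_{m_r}1$, and let $R\subseteq H$ be the common kernel of the linear forms $\ell K_{m_1}\cdots K_{m_r}$, where $r\ge0$. The {\em principal part} of $H$ is the graded system
\[
M=M_X=I/(I\cap R)\subseteq H/R .
\]
We denote by $k$ the largest integer such that $M^k\ne0$.
\end{definition}

We have $M^0=\Q1$ and $k\le n$. If $k$ were zero we would have $G_X=1$, which is excluded by Theorem 1.3 of \cite{Wu}. Hence $k\ge1$.

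For a local system $\V$ on the complement of a finite subset of $\C P^1$, with local monodromies $T_s$, the ramification is $\rf\V=\sum_s\rk(T_s-1)$. If $\V$ is irreducible and nontrivial then $\rf\V\ge2\rk\V$, and $\V$ is called {\em extremal} when equality holds \cite{CCGGK}. We write $\V_X$ for the local system of solutions of $\hat Q_X$.

\section{The principal part: statement of results}\label{results}

\begin{theorem}\label{mainA}
Let $X$ be any Fano manifold.

\noindent(1) The operator $Q_X$ is irreducible over $\C(t)$ and has order $\dim M$. Its D-module is $(M\otimes\C(t),\nabla)$, with cyclic element $1$.

\noindent(2) If $Y$ is a Fano manifold with $G_Y=G_X$, then there is a unique isomorphism $M_X\cong M_Y$ which preserves $1$, the grading and all $K_m$.

\noindent(3) The map $N^{k-2j}:M^j\to M^{k-j}$ is an isomorphism for $0\le j\le k/2$.

\noindent(4) The operator $\hat Q_X$ is irreducible and Fuchsian, and has order $\dim NM$. The local system $\V_X$ is nontrivial, and
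\[
\rf\V_X-2\rk\V_X=
\begin{cases}
0&\text{if $k$ is odd,}\\
\dim M^{k/2}-\dim M^{k/2-1}&\text{if $k$ is even.}
\end{cases}
\]
\end{theorem}

\begin{theorem}\label{mainB}
We have $k=n$ if and only if
\[
\sum_{c_1\cdot d=D}\lan\pt,\psi^{D-n-1}\pt\ran_{0,2,d}\ne0\quad\text{for some }D\ge n+1.\tag{$\ast$}
\]
Assume that $(\ast)$ holds.

\noindent(1) The Poincar\'e pairing induces a nondegenerate pairing on $M$. The D-module of $Q_X$ is self-adjoint, that is, its dual is its pullback by $t\mapsto-t$.

\noindent(2) The local system $\V_X$ is orthogonal if $n$ is odd, and symplectic if $n$ is even.

\noindent(3) If $n$ is odd, $\V_X$ is extremal. If $n$ is even, $\rf\V_X-2\rk\V_X<h^{n/2,n/2}(X)$.
\end{theorem}

By Theorem 4.1 of \cite{Wu}, condition $(\ast)$ holds if $n\le3$, or if every rational curve in $X$ has anticanonical degree at least $n/2$.

\section{A Frobenius structure from quantum K-theory}\label{frob}

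Let $p$ be an odd prime, and let $v$ be the valuation of $\C_p$ with $v(p)=1$. For $\nu\in\Q$ let $\calO_\nu$ be the ring of power series over $\C_p$ which converge for $v(t)\ge\nu$. It is a principal ideal domain, with Gauss valuation $v_\nu(\sum a_jt^j)=\min_j(v(a_j)+j\nu)$. Valuations of vectors and matrices refer to a fixed homogeneous $\Q$-basis; the choice is immaterial for large $p$. We write $\sigma$ for the substitution
\[
\sigma(t)=t^p/p!\,.
\]

\begin{definition}\label{epsfrob}
Let $V$ be a graded system and let $0<\eps<1$ be rational. An {\em $\eps$-Frobenius structure} on $V$ at $p$ is a series
\[
\Phi=L^{-1}\,\Phi_0\,\sigma(L),\qquad \Phi_0=b\,p^{-\mu},
\]
where $b\in\End(V\otimes\Q_p)$ and $b-1$ strictly raises degree, such that $A=\Phi\,p^{\mu}$ and $A^{-1}$ have entries in $\calO_{\eps/p}$ and satisfy $v_{\eps/p}(A^{\pm1})\ge-\eps$.
\end{definition}

Since $N\Phi_0=p\Phi_0N$, the series $\Phi$ is a horizontal isomorphism from $\sigma^\ast\nabla=\partial+pK(\sigma(t))$ to $\nabla$.

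\begin{theorem}\label{frobthm}
For each $\eps$, the graded system $H$ has an $\eps$-Frobenius structure at every sufficiently large prime.
\end{theorem}

We begin by recalling what we need from quantum K-theory. Identify $K^0(X)\otimes\Q$ with $H$ by the Chern character, so that the $m$-th Adams operation is $m^\mu$. Define $T(q,Q)\in\End(H)(q)[[Q]]$ by
\[
\chi(T\alpha\otimes\beta)=\chi(\alpha\otimes\beta)+\sum_{d\ne0}Q^{c_1\cdot d}\Big\lan\alpha,\frac\beta{1-q\mathcal L}\Big\ran^K_{0,2,d},
\]
where $\mathcal L$ is the cotangent line. Thus $T\alpha$ is the derivative at $\tau=0$, in the direction $\alpha$, of the K-theoretic J-function $J(\tau)$. For matrix series $F,F'$ in $Q$, we write $F\sim_\zeta F'$ if $F^{-1}F'$ is an invertible element of $\End(H)\otimes\C[[q-\zeta,Q]]$.

\medskip
\noindent(K1) The coefficients of $T$ have poles only at roots of unity. In integral bases, their Taylor coefficients at $q=0$ are integers, being Euler characteristics (\cite{Le}; section 3 of \cite{GT}).

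\medskip
\noindent(K2) The expansion of $J(\tau)$ at $q=1$ is a value of the J-function $J^f$ of the ``fake'' theory, in which $\chi$ is replaced by $\int\mathrm{ch}\cdot\mathrm{td}$ over the virtual class. The tangent spaces to the range of $J^f$ are modules over power series in $q-1$ and $Q$ (sections 5 and 6 of \cite{GT}).

\medskip
\noindent(K3) Let $\zeta$ be a primitive $m$-th root of unity, $m\ge2$. The function
\[
\rho_m(P,q)=\frac{1-P^mq^{m^2}}{\prod_{r=1}^m(1-Pq^r)}
\]
is regular at $(1,\zeta)$, and $\rho_m(P,\zeta)=1$. Let $\gamma_\zeta$ be an invertible power series in $P-1$ and $q-\zeta$ such that
\begin{equation}\label{gamma}
\gamma_\zeta(P,q)/\gamma_\zeta(Pq^m,q)=\rho_m(P,q).
\end{equation}
It is unique up to a factor independent of $P$. Let $\gamma_\zeta(X)=\prod_x\gamma_\zeta(e^{-x},q)$, where $x$ runs over the Chern roots of $TX$. Then
\[
T(q,Q)\sim_\zeta\gamma_\zeta(X)\,m^\mu\,T(q^{m^2},Q^m).
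\]

\medskip
\noindent(K4) The coefficients of $T(q,Q)^{-1}e^{-N}T(q,qQ)$ are Laurent polynomials in $q$ (section 9 of \cite{GT}; section 2.5 of \cite{IMT}).

\medskip
Statement (K3) is the condition at $\zeta$ in the adelic characterization of \cite{GT}, differentiated in $\tau$. We use the formulation with Adams operations, as in Theorem 2.1 of \cite{To} and in \cite{Gi}. There $q^m$ is taken as the local variable, and $\gamma_\zeta$ is written as an Euler-Maclaurin expansion of infinite products. With our normalization the product is $\prod_{r\ge1}(1-P^mq^{m^2r})/(1-Pq^r)$. The normalization can be checked on projective space, whose J-function has denominators $\prod_{r=1}^d(1-Pq^r)$: iterating (\ref{gamma}) gives
\[
\frac1{\prod_{r=1}^{md}(1-Pq^r)}=\frac{\gamma_\zeta(P,q)}{\gamma_\zeta(Pq^{md},q)}\cdot\frac1{\prod_{r=1}^d(1-P^mq^{m^2r})}.
\]

From now on we put $u=1-q$. The next lemma is a version of the confluence of quantum K-theory to quantum cohomology (cf.\ \cite{MR}).

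\begin{lemma}\label{conf}
There exists $U\in1+Q\End(H)[q,Q]$ such that
\[
S(q,t)=u^\mu\,(TU)(q,ut)\,u^{-\mu}=\sum_{D\ge0}S_D(q)\,t^D
\]
has the following properties.

\noindent(1) Each $S_D$ is regular at $q=1$, and $S(1,t)=L(t)$.

\noindent(2) At a primitive $m$-th root of unity, $S_D$ has a pole of order at most $(n+1)D/m$. It has no other finite poles.

\noindent(3) For large $p$, the Taylor coefficients at $q=0$ of all the $S_D$ lie in $\Z_p$.
\end{lemma}

\begin{proof}
By (K2), the expansion of $J(0)$ at $q=1$ is $J^f(a)$, where $a$ is the regular part of $J(0)-(1-q)$. A one-pointed stable map of anticanonical degree $1$ has no nontrivial automorphisms. Hence the coefficient of $Q$ in $J(0)$ has no pole other than $q=1$. It also vanishes at infinity, so $a=O(Q^2)$.

Let $T^f$ be the restriction to $H$ of the derivative of $J^f$ at $a$. The columns of $T$ and those of $T^f$ lie in the same tangent space. Both are bases, as both matrices are $1$ modulo $Q$. So $T\sim_1T^f$.

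Take $\alpha\in H^i$ and $\beta\in H^j$. For $D>0$, the coefficient of $Q^D$ in $\chi(T^f\alpha\otimes\beta)$ is a sum of integrals with insertions $\alpha$, $l$ coefficients of $a$, and
\[
\frac\beta{1-qe^\psi}=\beta\sum_{r\ge0}\frac{q^r(e^\psi-1)^r}{u^{r+1}}.
\]
If the curve class has degree $D_0$, then $D\ge D_0+2l$, and the virtual dimension is $n+D_0+l-1$. The pole therefore has order at most $n+D-i-j-l$. Order $n+D-i-j$ occurs only for $l=0$, and its coefficient is the cohomological two-point invariant. It follows that the $(H^i\to H^e)$-block of the coefficient of $Q^D$ in $T^f$ has a pole of order at most $D+e-i$, and that the coefficient of this power of $1/u$ is the corresponding block of $L$.

Thus (1) holds with $T^f$ in place of $TU$. Let $U$ be the Taylor polynomial of degree $n$, in $u$ and $Q$, of $T^{-1}T^f$. Then $(T^f)^{-1}TU\equiv1$ modulo $(u,Q)^{n+1}$, and (1) follows.

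The coefficient of $Q^D$ in $T$ has a pole of order at most $D+n$ at $q=1$, and no pole if $D=0$. The order is therefore at most $(n+1)D$, and (K1), (K3) give (2). Statement (3) follows from (K1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{frobthm}]
We shall construct a series $W(q,t)$ with $W(1,t)=A(t)$, whose coefficients are analytic on a disc containing all $p$-th roots of unity. The maximum principle will then bound $A$.

Put $\theta=\eps/(3n+3)$, and let $p$ be large in terms of $\theta$ and $X$. Let $B$ be the disc $v(u)\ge\theta/(p-1)$, with Gauss valuation $v_B$. Write $[r]_q=(1-q^r)/(1-q)$ and $[p]_q!=[1]_q\cdots[p]_q$. We use three elementary facts.

\noindent(a) The only roots of unity in $B$ are the $p$-th roots. A cyclotomic polynomial whose order is not a power of $p$ is a unit of valuation $0$ on $B$.

\noindent(b) We have $v_B([p]_q)=v_B([p]_q!)=\theta$, and $v_B(1-q^p)>\theta>3/(p-1)$.

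\noindent(c) If $v(y-1)\ge2/(p-1)$, then $v([p]_y/p-1)\ge2/(p-1)$.

\noindent Put
\[
q'=q^{p^2},\quad \eta=-\frac{\log q^p}u,\quad w=\frac{1-q'}{pu},\quad h=\rho_p(1,q)=\frac{1-q'}{u^p\,[p]_q!}.
\]
By (b) and (c), both $\eta$ and $w$ are equal to $[p]_q$ times a unit of valuation $0$ on $B$. Below, $\zeta$ denotes any primitive $p$-th root of unity. Note that $h(\zeta)=1$.

\medskip
\noindent{\em Step 1: the classical factor.}\ \ Let
\[
f(a,q)=\log\frac{\rho_p(e^{-ua},q)}{h}=\sum_{j\ge1}f_j(q)a^j,\qquad f_0=0 .
\]
With $P=e^{-ua}$, the argument of the logarithm is
\[
\frac{[p]_{Pq^p}}{[p]_{q^p}}\prod_{r=1}^{p-1}\Big(1+\frac{q^r}{[r]_q}\,\frac{1-P}u\Big)^{-1}.
\]
For $q\in B$ and $v(a)\ge2/(p-1)$, each factor differs from $1$ by an element of valuation at least $2/(p-1)$. Hence $f_j$ is analytic on $B$, and $v_B(f_j)\ge-2j/(p-1)$. Moreover $f_j(\zeta)=0$, so $f_j/\eta$ is analytic on $B$.

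The Bernoulli polynomials give a formal solution $F=\sum_{i\ge1}F_ia^i$ of the equation $F(a)-F(a+\eta)=f(a)$, namely
\[
F_i=-\frac1i\sum_{l\ge0}\binom{i+l-1}{l}B_l\,\eta^{l-1}f_{i+l-1}.
\]
The Bernoulli numbers satisfy $v(B_l)\ge-l/(p-1)$. For $i\le n$, the $l$-th term therefore has valuation at least
\[
-\theta-\tfrac{2(i-1)}{p-1}+l\big(\theta-\tfrac3{p-1}\big).
\]
Thus $F_1,\dots,F_n$ are analytic on $B$, with $v_B(F_i)\ge-2\theta$. Define $\Gamma(q)$ to be the cup product with $\prod_x\exp F(x,q)$. Then $\Gamma^{\pm1}$ is analytic on $B$, and $v_B(\Gamma^{\pm1})\ge-2n\theta$.

The sum defining $F_i$ also converges $(q-\zeta)$-adically, as $\eta(\zeta)=0$. The substitution $a\mapsto a+\eta$ sends $P$ to $Pq^p$. By (\ref{gamma}), the two series
\[
\exp F(a,q)\qquad\text{and}\qquad\gamma_\zeta(e^{-ua},q)\,h^{-ua/\log q^p}
\]
in $a$ and $q-\zeta$ satisfy the same difference equation, so their ratio is independent of $a$. Up to an invertible scalar series, the expansion of $\Gamma$ at $\zeta$ is therefore
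\begin{equation}\label{Gam}
u^\mu\,\gamma_\zeta(X)\,h^{-N/\log q^p}\,u^{-\mu}.
\end{equation}

\noindent{\em Step 2: cancellation of poles.}\ \ Define
\[
W(q,t)=S(q,t)^{-1}\,\Gamma(q)\,w^{-\mu}\,S\big(q',\,t^p/[p]_q!\big)\,w^\mu .
\]
We claim that the coefficients of $W^{\pm1}$, as series in $t$, are analytic on $B$. By (a) and Lemma \ref{conf}, only the points $q=\zeta$ need attention.

By (K4), the operator $E=e^{-N}q^{Q\partial_Q}$ preserves the module spanned by the columns of $T$ over $\C[[q-1,Q]]$. On this module $E-1$ is topologically nilpotent. Hence $E^s=\exp(s\log E)$ is an automorphism of the module for every $s\in\C[[q-1]]$. In other words, $T(q,Q)\sim_1e^{-sN}T(q,q^sQ)$.

We apply this with $q'$, which is a local coordinate at $\zeta$, in place of $q$, and with $s=\log h/\log q'$. Using (K3) and $p^\mu N=pNp^\mu$, we obtain
\[
T(q,Q)\sim_\zeta\gamma_\zeta(X)\,h^{-N/\log q^p}\,p^\mu\,T(q',hQ^p).
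\]
We may replace $T$ by $TU$ on both sides. Put $Q=ut$, so that $hQ^p=(1-q')\,t^p/[p]_q!$. By (\ref{Gam}), the inverse of the left side times the right side is $u^{-\mu}W(pu)^\mu$, up to an invertible scalar. As $u(\zeta)\ne0$, this proves the claim.

\medskip
\noindent{\em Step 3: the estimate.}\ \ By Lemma \ref{conf}, $S_D$ is a matrix over $\Z_p[q]$ divided by a product of cyclotomic polynomials. The one of order $p^i$ occurs at most $(n+1)D/p^i$ times if $i\ge1$, and $q-1$ does not occur. By (b) and (c), the cyclotomic polynomial of order $p^i$ has valuation $\theta$ on $B$ if $i=1$, and valuation $1$ if $i\ge2$. Evaluated at $q'$, it has valuation $1$ for all $i\ge1$. Hence
\begin{align*}
v_B(S_D(q))&\ge-(n+1)D\Big(\frac\theta p+\frac1{p(p-1)}\Big)\ge-\frac{2(n+1)\theta D}p,\\
v_B\big(S_D(q')/([p]_q!)^D\big)&\ge-\frac{(n+1)D}{p-1}-\theta D\ge-2\theta D .
\end{align*}
So in both $S(q,t)$ and $S(q',t^p/[p]_q!)$ the coefficient of $t^j$ has valuation at least $-2(n+1)\theta j/p$. The same holds for their inverses, since the constant terms are $1$. Conjugation by $w^\mu$ costs at most $n\theta$, and multiplication by $\Gamma^{\pm1}$ costs at most $2n\theta$. The coefficient of $t^j$ in $W^{\pm1}$ thus has Gauss valuation at least
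\[
-3n\theta-2(n+1)\theta j/p\ \ge\ -\eps-\tfrac23\,\eps j/p .
\]
These coefficients are analytic on $B$, so the same bound holds for their values at $q=1$. Finally, $w(1)=p$, so
\[
W(1,t)=L(t)^{-1}\,\Gamma(1)\,p^{-\mu}L(t^p/p!)\,p^\mu .
\]
The theorem follows, with $b=\Gamma(1)$.
\end{proof}

\section{Submodules of the quantum D-module}\label{direct}

Let $\calF\subset\C_p((t))$ be the union of the fields $\Frac\calO_\nu$ for $\nu<1/(p-1)$. The substitution $\sigma$ maps $\calO_{p\nu-1}$ onto the subring of $\calO_\nu$ consisting of series in $t^p$. Hence $\calF$ is a cyclic extension of $\sigma(\calF)$ of degree $p$.

Let $V$ be a graded system. A {\em submodule} of $V\otimes\calF$ will mean a $\nabla$-stable $\calF$-subspace. As $N$ is nilpotent, every $(\partial+N)$-stable subspace of $V\otimes\C_p((t))$ is spanned by constant vectors, and every horizontal map between such subspaces is constant. So for each submodule $\calS$ there is a subspace $\calS_0\subseteq V\otimes\C_p$ with
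\[
L\big(\calS\otimes\C_p((t))\big)=\calS_0\otimes\C_p((t)),
\]
and horizontal endomorphisms of $\calS$ act faithfully on $\calS_0$. Since $L(0)=1$, the space $\calS_0$ is the fibre of $\calS$ at $t=0$. We call $\calS$ {\em $\Phi$-stable} if $\Phi(\sigma^\ast\calS)=\calS$. This is equivalent to $\Phi_0\calS_0=\calS_0$.

The bounds in Definition \ref{epsfrob} are needed for the next result.

\begin{proposition}\label{key}
Let $V$ be a graded system. Let $\eps$ be sufficiently small and $p$ sufficiently large, in terms of $V$, and let $\Phi$ be an $\eps$-Frobenius structure at $p$. If $\calS$ is a $\Phi$-stable submodule, then the reduction of $\calS_0$ is a graded subspace of $V\otimes\bar\F_p$ which is stable under all $K_m$.
\end{proposition}

\begin{proof}
Let $r=\dim\calS\ge1$. Suppose that the ratios of the Pl\"ucker coordinates of $\calS$ lie in $\Frac\calO_\nu$, where $\eps/p\le\nu<1/(p-1)$. The same then holds for $\sigma^\ast\calS=\Phi^{-1}\calS$, so the ratios for $\calS$ lie in $\Frac\calO_{p\nu-1}$. Iterating, we reach $\nu=\eps/p$, and one more step shows that the ratios lie in $\Frac\calO_{\eps-1}$.

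The line $\Lambda^r\calS$ therefore has a generator $y\in\Lambda^rV\otimes\calO_{\eps-1}$ which vanishes nowhere on the disc. It satisfies
\begin{equation}\label{y}
\nabla y=a\,y,\qquad(\Lambda^rA)\,p^{-\mu}\sigma(y)=c\,y,
\end{equation}
where $a\in\calO_{\eps-1}$ and $c$ is a unit of $\calO_{\eps/p}$. As $N$ is nilpotent, $a(0)=0$.

Write $y=\sum y_jt^j$, and let $y_{j,e}$ be the component of $y_j$ of degree $e$. Let $e_0$ be the least $e$ with $y_{0,e}\ne0$. The second equation at $t=0$ gives $c(0)=p^{-e_0}$. As $c$ is a unit, $v_{\eps/p}(c)=-e_0$. The first equation reads
\[
(j+N)y_j=\sum_{i\ge1}(a_i-K_i)\,y_{j-i},
\]
where $a=\sum a_it^i$. By induction, $y_j$ lies in degrees at least $e_0+1-j$ for $j\ge1$. Hence every nonzero component other than $y_{0,e_0}$ satisfies
\[
\lambda:=j+e-e_0\ge1,\qquad j\le\lambda+e_0\le(e_0+1)\lambda .
\]

Scale $y$ so that $v_{\eps/p}(y)=0$. By (\ref{y}), the series $p^{e_0-\mu}\sigma(y)$ has Gauss valuation at least $-r\eps$. Its component in degree $e$ and order $t^{pj}$ has valuation $v(y_{j,e})-\lambda+j\eps$. So, for $(j,e)\ne(0,e_0)$,
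\[
v(y_{j,e})\ge\lambda-(j+r)\eps\ge\lambda\big(1-(e_0+1+r)\eps\big)\ge\tfrac12 .
\]
The last inequality holds for small $\eps$, because $e_0$ and $r$ are bounded in terms of $V$.

It follows that $v(y_{0,e_0})=0$, that $y$ has integral coefficients, and that its reduction $\bar y$ is a nonzero constant vector of pure degree $e_0$. This is the Pl\"ucker vector of the reduction of $\calS_0$, which is therefore graded. Some coordinate of $y$ is invertible as an integral power series, so $a$ is integral too. Reducing $\nabla y=ay$ gives $K(t)\bar y=\bar a(t)\bar y$. Thus each $K_m$ preserves the line spanned by $\bar y$, and hence the corresponding subspace.
\end{proof}

\begin{proposition}\label{kernel}
Let $V$ be a graded system, and let $\ell$ be a rational linear form on $V$ which vanishes in positive degrees. Let $R$ be the common kernel of the forms $\ell K_{m_1}\cdots K_{m_r}$. If $\eps$ is sufficiently small, $p$ is sufficiently large, and $\Phi$ is an $\eps$-Frobenius structure at $p$, then the kernel of
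\[
\ell L:V\otimes\calF\to\C_p((t))
\]
is $R\otimes\calF$, and it is $\Phi$-stable.
\end{proposition}

\begin{proof}
The kernel $\calS$ is a submodule which contains $R\otimes\calF$. From $\ell\Phi_0=\ell$ we get $\ell L\Phi=\sigma(\ell L)$. Hence $\Phi(\sigma^\ast\calS)\subseteq\calS$, and equality holds by dimension. We have $\calS_0\subseteq\ker\ell$. By Proposition \ref{key}, the reduction of $\calS_0$ is annihilated by all the forms $\ell K_{m_1}\cdots K_{m_r}$. A maximal independent set of these forms remains independent modulo any large prime, so $\dim\calS\le\dim R$.
\end{proof}

We now prove the first three parts of Theorem \ref{mainA}. Fix a small $\eps$, a large $p$, and an $\eps$-Frobenius structure on $H$.

\medskip
\noindent{\em 1. Irreducibility}

By Proposition \ref{kernel}, $\Phi$ induces an $\eps$-Frobenius structure on $V=H/R$, and $\ell L$ is injective on $V\otimes\calF$. Hence $\ell$ is nonzero on $\calS_0$ for every nonzero submodule $\calS$. The map $\Phi_0$ is block triangular, with scalar diagonal blocks $p^{-j}$. It is therefore diagonalizable, and its eigenvalue $1$ is simple.

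Let $\calS$ be the sum of all simple submodules of $V\otimes\calF$. Finite Galois extensions of differential fields preserve semisimplicity, so $\Phi(\sigma^\ast\calS)$ is semisimple. Hence $\calS$ is $\Phi$-stable.

The horizontal endomorphisms of $\calS$ form a semisimple subalgebra of $\End(\calS_0)$, which is normalized by $\Phi_0$. It is then normalized by the Zariski closure of the group generated by $\Phi_0$. This closure is a torus, since the eigenvalues of $\Phi_0$ are powers of $p$. A torus of automorphisms of a product of matrix algebras fixes a complete set of primitive orthogonal idempotents. So $\calS$ is a direct sum of simple submodules, each of which is $\Phi$-stable. On the fibre of each summand $\ell$ is nonzero and $\ell\Phi_0=\ell$, so $\Phi_0$ has eigenvalue $1$ there. There can be only one summand.

Thus $\calS$ is the unique simple submodule, and $\calS\subseteq M\otimes\calF$. By Proposition \ref{key}, the reduction of $\calS_0$ is nonzero, graded and stable under all $K_m$. For large $p$ the forms $\ell K_{m_1}\cdots K_{m_r}$ have no common kernel on $V\otimes\bar\F_p$, so this reduction contains $1$. It then contains all vectors $K_{m_1}\cdots K_{m_r}1$, and for large $p$ these span a space of dimension $\dim M$. We conclude that
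\begin{equation}\label{simple}
M\otimes\calF\text{ is simple and $\Phi$-stable.}
\end{equation}

Choosing a field isomorphism $\C\cong\C_p$, we see that $M\otimes\C(t)$ is simple. In particular $1$ is a cyclic element, and $\ell L$ is an isomorphism onto the D-module generated by $G_X$. This proves Theorem \ref{mainA} (1).

\medskip
\noindent{\em 2. The grading and the product}

Suppose that $G_X=G_Y$. We apply Proposition \ref{kernel} to $H_X\oplus H_Y$ and the form $\ell_X-\ell_Y$. The vector $(1,1)$ lies in the kernel, so
\[
\ell_X(K_{m_1}\cdots K_{m_r}1)=\ell_Y(K_{m_1}\cdots K_{m_r}1)
\]
for all $m_1,\dots,m_r$. These numbers determine $M$. Indeed, $M$ is the quotient of the free graded algebra on the symbols $K_m$ by the left ideal of those $x$ such that $\ell(x'x1)=0$ for all $x'$. The isomorphism is unique because $1$ generates $M$. This proves Theorem \ref{mainA} (2).

\medskip
\noindent{\em 3. Purity and the hard Lefschetz theorem}

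Fix an isomorphism $\iota:\bar\Q_p\cong\C$. We use two theorems on overconvergent $F$-isocrystals, with coefficients in $\bar\Q_p$, on a smooth curve over $\F_p$.

\noindent(P1) An irreducible one is $\iota$-pure of some weight (Abe \cite{Ab}, together with Lafforgue \cite{La}).

\noindent(P2) Suppose that one is $\iota$-pure of weight $w$ and is unipotent at a boundary point. Then Frobenius acts with weight $w+i$ on the $i$-th graded piece of the monodromy filtration at that point (Crew \cite{Cr}, Theorem 10.8).

Put $t=\pi s$, where $\pi^{p-1}=-p$. Then $\sigma(s)=-s^p/(p-1)!$, which is a lift of Frobenius by Wilson's theorem. The series $\Phi^{\pm1}$ converge on an $s$-disc of radius greater than $1$. So, by (\ref{simple}), the triple $(M,\nabla,\Phi)$ defines an overconvergent $F$-isocrystal $\mathcal E$ on the multiplicative group over $\F_p$.

The series $L^{\pm1}$ have positive radius of convergence, by their defining recursions. The identity $L=\Phi_0\,\sigma(L)\,\Phi^{-1}$ extends convergence from $v(t)\ge\nu$ to $v(t)\ge(\nu+1)/p$. Hence they converge for $|s|<1$ (Dwork's trick). On this disc $L$ identifies $\nabla$ with $\partial+N$, so $\mathcal E$ is unipotent at $0$.

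Next, $\mathcal E$ is irreducible. A subobject is a $\nabla$-stable subbundle on an annulus around $|s|=1$. On the inner part of the annulus, $L$ carries it to a $(\partial+N)$-stable subbundle, which is constant. So it extends across $|s|<1$ and gives a submodule of $M\otimes\calF$. By (\ref{simple}) it is zero or everything.

We can now apply (P1) and (P2). The space of nearby cycles at $0$ is $M\otimes\bar\Q_p$, with monodromy operator $\pm N$. Frobenius acts on it by $\Phi_0$, up to a factor $e^{cN}$ which depends on the choice of logarithm. It preserves the filtration by the subspaces $M^{\ge j}$, and acts by $p^{-j}$ on the $j$-th quotient. This filtration is therefore the filtration by Frobenius weights, where $M^j$ has weight $-2j$. By (P2) it is the monodromy filtration of $N$, up to a shift. The extreme degrees are $0$ and $k$, so its centre is $k/2$. This proves Theorem \ref{mainA} (3).

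\section{The regularized operator}\label{reg}

Let $\calM$ be the module over the Weyl algebra $\C[t]\lan\partial_t\ran$ which is generated by $M\otimes\C[t]$ inside $M\otimes\C[t,t^{-1}]$, where $\partial_t$ acts as $t^{-1}\nabla$. Let $\hat\calM$ be its Fourier transform, that is, the same space with $\lambda=\partial_t$ and $\partial_\lambda=-t$. In this section we write $M$ for $M\otimes\C$.

\begin{lemma}\label{fourier} $ $

\noindent(1) The module $\calM$ is simple, and $\dim\calM/t\calM=\dim M/NM$.

\noindent(2) The module $\hat\calM$ is isomorphic to the module generated by $\lambda^{-1}\hat G_X(\lambda^{-1})$.
\end{lemma}

\begin{proof}
(1) By Theorem \ref{mainA} (1), a proper quotient of $\calM$ is supported at $t=0$. On such a module the eigenvalues of $t\partial_t$ are negative integers. The image of $M[t]$ in it is a quotient of some $M[t]/t^jM[t]$, on which the eigenvalues are nonnegative. So this image is zero, and $\calM$ is simple.

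For the connection $\partial+N$ we have $\partial_t^j\alpha=N(N-1)\cdots(N-j+1)\alpha\,t^{-j}$. Hence $L$ identifies $\calM\otimes_{\C[t]}\C[[t]]$ with $M[[t]]\oplus t^{-1}(NM)[t^{-1}]$. The cokernel of $t$ on this module is $M/NM$.

(2) Define $c_{-1}=1$ and
\[
c_j=N(N+1)\cdots(N+j)\ \ (j\ge0),\qquad c_j=\big((N-1)\cdots(N+j+1)\big)^{-1}\ \ (j\le-2).
\]
Then $c_j=(N+j)c_{j-1}$ for all $j\in\Z$. For $y\in\calM$, write $Ly=\sum\alpha_jt^j$ and put
\[
\Lambda(y)=\sum_jc_j\,\lambda^{-j-1-N}\alpha_j\ \in\ M((\lambda^{-1}))[\log\lambda].
\]
The recursion gives $\Lambda\partial_t=\lambda\Lambda$ and $\Lambda t=-\partial_\lambda\Lambda$.

As $k\ge1$, hard Lefschetz shows that $N1\ne0$ in $M$. So there is a linear form $\ell'$, supported on $M^1$, with $\ell'N=\ell$ and $\ell'N^2=0$. Then
\[
\ell'\Lambda(1)=\sum_{j\ge0}j!\,g_j\,\lambda^{-j-1}=\lambda^{-1}\hat G_X(\lambda^{-1}).
\]
Since $\hat\calM$ is simple, it is generated by $1$, and $\ell'\Lambda$ is injective.
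\end{proof}

\begin{proof}[Proof of Theorem \ref{mainA} (4)]
By Lemma \ref{fourier}, the D-module of $\hat Q_X$ in the variable $\lambda=1/t$ is $\hat\calM\otimes_{\C[\lambda]}\C(\lambda)$. It is simple, so $\hat Q_X$ is irreducible.

By Theorem 1.3 of \cite{Ch}, the quantum connection is formally isomorphic at $t=\infty$ to a direct sum of regular singular connections twisted by exponentials $e^{ct}$. The same holds for its subquotient $M$. The only finite singularity of $\calM$ is the regular one at $t=0$. For such a module, the stationary phase formulae \cite{Ma} give two facts. First, $\hat\calM$ has regular singularities everywhere, including $\lambda=\infty$. Second, its monodromy representation at $\lambda=\infty$ is that of the vanishing cycles of $\calM$ at $t=0$, which here is $e^{\pm2\pi iN}$ acting on $NM$. Hence $\hat Q_X$ is Fuchsian, and
\[
\rk\V_X=\dim NM,\qquad\rk(T_\infty-1)=\dim N^2M .
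\]

As $\hat\calM$ is simple and regular, it is the middle extension of its local system. This local system is nontrivial, for otherwise $\hat\calM\cong\C[\lambda]$, whereas $\partial_\lambda=-t$ is injective on $\calM$. We compute the Euler characteristic of the de Rham complex of $\hat\calM$ on the affine line in two ways. The Euler-Poincar\'e formula and Lemma \ref{fourier} (1) give
\[
\rk\V_X-\sum_{s\ne\infty}\rk(T_s-1)=-\dim\calM/t\calM=\dim NM-\dim M .
\]
The sum over the finite singular points is therefore $\dim M$, and
\[
\rf\V_X-2\rk\V_X=\dim M-2\dim NM+\dim N^2M .
\]
The right side is the number of Jordan blocks of $N$ of size one. By Theorem \ref{mainA} (3), there are none if $k$ is odd, and there are $\dim M^{k/2}-\dim M^{k/2-1}$ of them if $k$ is even.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainB}]
The class $\pt$ is a multiple of $N^n1$, so it lies in $I$. Hence $k=n$ if and only if $\pt\notin R$. By Proposition \ref{kernel} this means $\ell(L\,\pt)\ne0$, which is $(\ast)$.

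(1) Let $I'\subseteq I$ be the span of the vectors $K_{m_1}\cdots K_{m_r}\pt$. The $K_m$ are self-adjoint, so $R=(I')^\perp$. If $\pt\notin R$, then the graded space $I'$ contains $1$, so $I'=I$ and $M=I/(I\cap I^\perp)$. The induced pairing is nondegenerate. The identity $(-1)^\mu K(-t)(-1)^\mu=-K(t)$ then gives the self-adjointness.

(2) The Fourier transform commutes with duality up to the sign change $t\mapsto-t$. So $\V_X$ is self-dual, by (1). Being irreducible, it is orthogonal or symplectic. Its monodromy at $\lambda=\infty$ is unipotent, with exactly one Jordan block of size $n$. Blocks of even size occur in pairs in an orthogonal group, and blocks of odd size occur in pairs in a symplectic group. This determines the sign.

(3) This follows from Theorem \ref{mainA} (4), since $I$ consists of algebraic classes and $M^j\ne0$ for $0\le j\le n$.
\end{proof}

\begin{example} The cubic threefold

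Here $G_X=\sum_d(3d)!\,t^{2d}/(d!)^5$. We have $I=H$ and $k=3$, so $M=H$ has dimension $4$. Thus
\[
Q_X=\partial^4-12t^2(3\partial+2)(3\partial+4).
\]
This is the operator of Example 5.1 of \cite{GS}, with $q=t^2$ and $\hbar=1$. The matrix obtained there by Birkhoff factorization is that of $\frac12K(t)$. By Theorem \ref{mainA} (2), any Fano manifold with this quantum period has the same principal part. The regularized operator has order $3$. Its ramification is $4$ at the finite singular points and $2$ at $\lambda=\infty$, so it is extremal.
\qed
\end{example}

\begin{example} Two surfaces with the same Betti numbers

For $\C P^1\times\C P^1$, the space $I$ is invariant under the exchange of the factors, so it is spanned by $1$, $c_1$, $\pt$. The graded pieces of $M$ have dimensions $1,1,1$, and $\V_X$ is extremal of rank $2$.

For the blow-up of $\C P^2$ at a point, $K_1c_1$ is the class of the exceptional curve, so $M=H$. The dimensions are $1,2,1$. Again $\V_X$ has rank $2$, but now $\rf\V_X-2\rk\V_X=1$. Both values agree with those found in \cite{CCGGK} by computing the operators.
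\qed
\end{example}

\end{document}
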